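# Fixed-profile soliton resolution fails for wave maps into the round sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ we construct a smooth forward-global wave map from $\mathbb R^{1+2}$ into the round sphere $S^2$, with energy arbitrarily close to $4\pi d$, whose subsequential limits include every normalized harmonic map of degree $d$. For $d\ge2$, the shapes, conformal classes, degrees and number of its solitons all depend on the sequence of times. This disproves the soliton resolution conjecture for wave maps into $S^2$ in its fixed-profile form, as well as the analogue of the conformal-class reformulation recently proposed for the quintic wave equation.

## 1. Introduction

A wave map $u:I\times\mathbb R^2\to S^2\subset\mathbb R^3$ solves
$$\Box u=(|\nabla u|^2-|u_t|^2)u,\qquad \Box=\partial_t^2-\Delta,$$
and conserves $E(u)=\frac12\int|\partial u|^2$, where $\partial=(\partial_t,\nabla)$. Write $x=x_1+ix_2$ and $r=|x|$, and identify $S^2$ with $\mathbb C\cup\{\infty\}$. The finite-energy harmonic maps are the rational functions of $x$ or of $\bar x$. Those of degree $\pm d$ have energy $4\pi d$. A *soliton* is a Lorentz transform of a nonconstant harmonic map.

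A *decomposition* of $u$ along $t_n\to\infty$ is an identity
$$\partial u(t_n,x)=\sum_{j=1}^J\frac1{\lambda_{j,n}}(\partial\Xi_j)\Big(0,\frac{x-x_{j,n}}{\lambda_{j,n}}\Big)+V_n(x).\tag{1.1}$$
Here the $\Xi_j$ are solitons, and $\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}}\to\infty$ for $i\ne j$. Of the remainder we require only that $\lambda_nV_n(x_n+\lambda_n\,\cdot)\rightharpoonup0$ in $L^2$ for all choices of $x_n,\lambda_n$. This allows the gradient of a free wave plus an error tending to zero in $L^2$.

The soliton resolution conjecture, in its fixed-profile form, asserts that one list $\Xi_1,\dots,\Xi_J$, depending only on $u$, serves for every sequence $t_n\to\infty$. See [DJKM1, G, EM] for discussions of the conjecture for wave maps. One may also allow $n$-dependent rotations of the domain and target. This makes no difference below, since rotations converge along subsequences.

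### Previous results

- The conjecture is true for equivariant maps into $S^2$. Duyckaerts, Kenig, Martel and Merle [DKMM] proved the co-rotational case, and Jendrej and Lawrie [JL] treated all equivariance classes. The scale need not converge, as Pillai [P] showed.
- Without symmetry, Grinis [G] proved energy quantization inside the light cone along a sequence of times. Duyckaerts, Jia, Kenig and Merle [DJKM2] described finite-time blow-up at energies slightly above $4\pi$.
- Engelstein and Mendelson [EM] obtained non-unique bubbles for a specially constructed four-dimensional target with a non-analytic metric. To my knowledge, no change of shape modulo symmetries was known for $S^2$ or for any analytic target.
- For the scalar energy-critical wave equation in dimensions three and five, Chen, Holmer and Shen [CHS1, CHS2] disproved fixed-profile resolution by moving one soliton a small distance inside its conformal class. They conjectured that the number of solitons and their conformal classes remain fixed. In dimension three they showed that this is equivalent to an open isolation problem for stationary states [CHS3].

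### New results

Let
$$M=M_d=\{P/R:\ P,R\text{ monic and coprime},\ \deg P=d-1,\ \deg R=d\}.$$
These are the rational maps of degree $d$ with expansion $1/x+O(|x|^{-2})$ at infinity. The coefficients identify $M$ with the complement of an algebraic subset of $\mathbb C^{2d-1}$, so $M$ is open and connected. Every rational map of degree $d$ that is unbranched at infinity can be brought into $M$ by rotations and a dilation.

**Theorem 1.** *Let $d\ge1$, $Q_0\in M_d$, $k\ge3$ and $\varepsilon>0$. There is a smooth wave map $u:[0,\infty)\times\mathbb R^2\to S^2$, with $\partial u(0)\in H^l$ for all $l$, such that:*

*(a) $\|u(0)-Q_0\|_{\infty}+\|\nabla(u(0)-Q_0)\|_{H^k}+\|u_t(0)\|_{H^k}<\varepsilon$.*

*(b) For every $Q\in M_d$ there are $t_n\to\infty$ such that $u(t_n+\cdot,\cdot)\to Q$ in $C^\infty_{\rm loc}(\mathbb R^{1+2})$.*

*(c) If $\bar\partial u$ denotes the antiholomorphic part of $\nabla u$, then*
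$$\lim_{L\to\infty}\ \sup_{t\ge L}\int_{r\le t-L}\big(|u_t|^2+|\bar\partial u|^2\big)\,dx=0.$$

**Corollary 2.** *Take $\varepsilon$ so small that $E(u)<4\pi(d+1)$. Let $1\le J\le d$, and let $\omega_1,\dots,\omega_J$ be rational maps with $\omega_j=\frac1{Jx}+O(|x|^{-2})$ whose degrees sum to $d$. There is a sequence $t_n\to\infty$ such that every decomposition (1.1), along any subsequence, consists exactly of $\omega_1,\dots,\omega_J$, up to order, translations and dilations.*

*Proof.* For large $n$, the map $\sum_j\omega_j(x-jn)$ lies in $M$. By (b) we can choose $t_n$ so that $\partial u(t_n,\cdot+jn)\to(0,\nabla\omega_j)$ locally for each $j$.

Translate (1.1) by $jn$ and take weak limits along a subsequence. The remainder disappears, as does every soliton whose translated parameters leave all compact sets. At most one soliton remains. Hence exactly one remains, and it is a translate and dilate of $\omega_j$. Different $j$ give different solitons.

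By asymptotic orthogonality, the energies of all solitons in (1.1) sum to at most $E(u)$. Each soliton has energy at least $4\pi$, so there are no others. ∎

For $d\ge2$, the number of solitons therefore cannot be fixed. The case $J=1$ also gives a continuum of inequivalent profiles. Indeed, the spherical diameter of the set of critical values is invariant under conformal maps of the domain and isometries of the target. For $x^{d-1}/(x^d+c)$ with $c>0$, this diameter is positive, depends continuously on $c$, and tends to zero as $c\to\infty$.

Thus **both fixed-profile and fixed-conformal-class resolution fail at energies arbitrarily close to $8\pi$**. These changes of shape and splittings cannot occur below $8\pi$. At such energies a decomposition has at most one soliton, of degree $\pm1$, and all harmonic maps of degree $\pm1$ are congruent.

The theorem does not contradict the weaker conjecture that $u(t)$, minus radiation, approaches the set of all multi-soliton configurations; compare [JLS] for the heat flow. It also makes no claim about finite-time blow-up or compactly supported perturbations.

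### Method

The key idea comes from [CHS1, CHS2]. A radiation packet of amplitude $\eta$ gives a soliton an impulse of order $\eta^2$, described at high frequency by a line transform. After a time of order $\eta^{-2}$, the displacement is of order one.

Their implementation uses threshold resolvent expansions at one fixed state and the semilinear Strichartz theory. Here the nonlinearity contains derivatives, and the soliton must explore a noncompact moduli space. Two further ingredients make this possible.

First, $(u_t,\bar\partial u)$ solves a linear Dirac system along $u$. This is the familiar Bogomolny structure; see for instance [BKT]. It controls the long drift by energy estimates alone.

Second, we work in reversed time, as in backward constructions going back to Merle [M]. Each packet is then much stronger than all its predecessors, so their errors and residual velocities are negligible. The theorem reduces to a controllability statement on $M$.

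## 2. Preliminaries

### Norms

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\langle f,g\rangle=\operatorname{Re}\int f\bar g\,dx$. A *symbol of order $j$* is a smooth function of $x$ with $|\nabla^nf|\lesssim_n\langle x\rangle^{j-n}$. We use norms that include time derivatives:
$$|f|_k(t,x)=\sum_{|\alpha|\le k}\|\partial^\alpha f(t)\|_{L^2(B(x,1))},\qquad 
\|f\|_k(t)=\sum_{|\alpha|\le k}\|\partial^\alpha f(t)\|_{L^2}\simeq\big\||f|_k\big\|_{L^2_x}.$$
For $k\ge2$, Sobolev's inequalities give $|f|\lesssim|f|_k$ and $|fg|_k\lesssim|f|_k|g|_k$, together with the usual composition estimates.

We use the classical local theory, which follows from energy estimates [SS]. For $k\ge3$, data with $\partial u\in H^k$ have a unique local solution, with finite speed of propagation. It continues as long as $\|\partial u\|_\infty$ stays bounded. On such a bounded time interval, each higher Sobolev norm of $\partial u$ is bounded in terms of its initial value. Solutions depend continuously on their data, on compact time intervals, for the distance $\|u-u'\|_\infty+\|\partial(u-u')\|_k$.

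For a function on $\{t\le0\}$, define the *exterior norm*
$$\begin{aligned}\|f\|_{X_k}={}&\sup_{t\le0,\ r\ge|t|}\langle t\rangle^{3/4}|f|_{k+1}+\sup_{t\le0}\ \langle t\rangle^{1/3}\big\||\partial f|_k\big\|_{L^2(r\ge|t|)}\\
&+\sup_{c\ge0,\ \tau\ge1}\tau^{-1/5}\int_{-\tau}^0\big\||\partial f|_k\big\|_{L^2(c\le t+r\le c+1)}\,dt.\end{aligned}$$
It controls $\|f(0)\|_\infty+\|\partial f\|_k(0)$ on the whole plane. Also,
$$\|f\|_{X_k}\lesssim\sup_{t\le0}\Big(\langle t\rangle^{3/4}\sup_{r\ge|t|}|f|_{k+1}+\langle t\rangle^{4/5}\big\||\partial f|_k\big\|_{L^2(r\ge|t|)}\Big).\tag{2.1}$$
Differences of sphere-valued maps are taken in $\mathbb R^3$ unless a coordinate is specified. For $Q,Q'\in M$, the norm $\|Q-Q'\|_{X_k}$ is finite and tends to zero as $Q'\to Q$.

Let $\mathcal A$ be the class of smooth wave maps on $\{t\le0\}$ with $\partial u\in C_tH^l$ and $\|u-Q\|_{X_l}<\infty$ for all $l$. It does not depend on the choice of $Q\in M$, and it contains $M$.

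### Coordinates

In the stereographic coordinate $w$, the equation is
$$\Box w=\mathcal F(w):=G(w)\mathcal N(w,w),\qquad G(w)=\frac{2\bar w}{1+|w|^2},\qquad \mathcal N(f,g)=f_tg_t-\nabla f\cdot\nabla g.$$
Fix $Q=P/R\in M$ and put $\Lambda^2=|P|^2+|R|^2$. Near $Q$ we use the coordinate $\zeta$ defined by
$$w=\frac{P+\bar R\zeta}{R-\bar P\zeta}.$$
Set
$$\kappa=\frac{RP'-PR'}{\Lambda^2},\quad (q_0,q_1,q_2)=(0,\kappa,i\kappa),\quad A=\frac{2\operatorname{Im}(\bar P\,dP+\bar R\,dR)}{\Lambda^2}.$$
Let $D=\partial-iA$, $D_\pm=D_1\pm iD_2$ and $\partial_\pm=\partial_1\pm i\partial_2$. The coefficients $\kappa$ and $A$ are symbols of orders $-2$ and $-1$. The curvature is
$$B=\partial_1A_2-\partial_2A_1=4|\kappa|^2=\Delta\log\Lambda^2.$$

The map $u$ is the image of $0$ under the Möbius action of
$$U=\frac1{\Lambda\sqrt{1+|\zeta|^2}}\begin{pmatrix}\bar R&P\\-\bar P&R\end{pmatrix}\begin{pmatrix}1&\zeta\\-\bar\zeta&1\end{pmatrix}\in SU(2).$$
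Matrix multiplication shows that the second column of $U^{-1}\partial_\alpha U$ is $(\psi_\alpha,\frac i2(A_\alpha+a_\alpha))$, where
$$\psi_\alpha=\frac{D_\alpha\zeta+q_\alpha+\bar q_\alpha\zeta^2}{1+|\zeta|^2},\qquad a_\alpha=a_\alpha[\zeta]=\frac{2\operatorname{Im}\big(\bar\zeta(D_\alpha\zeta+2q_\alpha)\big)}{1+|\zeta|^2}.\tag{2.2}$$
With $\nabla_\alpha=D_\alpha-ia_\alpha$, the Maurer–Cartan equation gives $\nabla_\alpha\psi_\beta=\nabla_\beta\psi_\alpha$. It also shows that the curvature of $A+a$ is the pulled-back area form. The wave map equation is $\nabla_0\psi_0=\nabla_1\psi_1+\nabla_2\psi_2$. Hence
$$\Psi=(v,\beta):=(\psi_0,\psi_1+i\psi_2)=\frac{(\zeta_t,\ D_+\zeta+2\bar\kappa\zeta^2)}{1+|\zeta|^2}\tag{2.3}$$
satisfies
$$\partial_t\Psi=(\mathcal D+\mathfrak a)\Psi,\qquad \mathcal D=\begin{pmatrix}0&D_-\\D_+&0\end{pmatrix},\quad \mathfrak a=i\begin{pmatrix}a_0&-a_-\\-a_+&a_0\end{pmatrix},\tag{2.4}$$
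where $a_\pm=a_1\pm ia_2$. The operator $\mathcal D$ is elliptic and skew-adjoint, and $\mathfrak a$ is skew-Hermitian.

The density $|\Psi|^2\simeq|u_t|^2+|\bar\partial u|^2$ is independent of the frame. Its integral, the *excess*, is conserved for every wave map with $\partial u\in C_tH^k$.

For large $r$, put $\zeta'=(\bar R/R)\zeta$. Then $w=(Q+\zeta')/(1-\bar Q\zeta')$, and $(\bar R/R)D\zeta-\partial\zeta'$ equals $\zeta'$ times a symbol of order $-3$. Suppose that $Q_*\in M$ is near $Q$. Its coordinate $\zeta_*$ is a symbol of order $-2$. For bounded $|\zeta|_{k+1}$, the chain rule therefore gives
$$\begin{aligned}|u-Q_*|_{k+1}&\lesssim|\zeta-\zeta_*|_{k+1},\\ |\partial(u-Q_*)|_k&\lesssim|D(\zeta-\zeta_*)|_k+\langle x\rangle^{-2}|\zeta-\zeta_*|_k.\end{aligned}\tag{2.5}$$
The analogous estimates hold in both directions for the coordinate $w$, where it is bounded. The last term of (2.5) is harmless in exterior norms, since $\|\langle x\rangle^{-2}\|_{L^2(r\ge\tau)}\lesssim\langle\tau\rangle^{-1}$.

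### Tangent vectors and lines

In the coordinate $\zeta$, the tangent vectors to $M$ at $Q$ are
$$Z=\frac{R\dot P-P\dot R}{\Lambda^2},\qquad \deg\dot P\le d-2,\quad \deg\dot R\le d-1.$$
They are symbols of order $-2$ and satisfy $D_+Z=0$. By coprimality, $Z=0$ only if $\dot P=\dot R=0$.

**Lemma 3.** *If $Z\ne0$, there are $x_0,\nu\in\mathbb C$ with $|\nu|=1$ such that*
$$\int_{\mathbb R}\operatorname{Im}(\bar Z\kappa\nu)(x_0+t\nu)\,dt>0.$$

*Proof.* Replacing $\nu$ by $-\nu$ changes the sign. So if the claim fails, all line integrals of the integrable one-form $\operatorname{Im}(\bar Zq)$ vanish. By the Fourier slice identity, this form is closed.

By (2.2), $4\operatorname{Im}(\bar Zq)$ is the variation of the connection in the direction $Z$. The variation of $B=\Delta\log\Lambda^2$ therefore vanishes. Thus $\Lambda^{-2}\operatorname{Re}(\bar P\dot P+\bar R\dot R)$ is harmonic. It tends to zero at infinity, so
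$$\bar P\dot P+\bar R\dot R+P\overline{\dot P}+R\overline{\dot R}=0$$
as a polynomial in $x$ and $\bar x$. The coefficient of $\bar x^d$ gives $\dot R=0$. The coefficient of $\bar x^{d-1}$ then gives $\dot P=0$. ∎

## 3. A linear wave with positive impulse

Set
$$\Theta(t,x)=\langle t\rangle^{-1/2}\langle|t|-r\rangle^{-10}.$$
We repeatedly use $\langle t\rangle\lesssim\langle x\rangle\langle|t|-r\rangle$ and the bounds
$$\|\Theta\|_{L^2}\lesssim1,\qquad \|\langle x\rangle^{-2}\Theta\|_{L^2}\lesssim\langle t\rangle^{-2},\qquad \|\langle x\rangle^{-2}\Theta\|_{L^1}\lesssim\langle t\rangle^{-3/2}.\tag{3.1}$$

**Lemma 4.** *For every tangent vector $Z\neq0$ there is a smooth solution of $\varphi_{tt}=D_-D_+\varphi$ on $\mathbb R^{1+2}$ such that*
$$|\partial^\alpha\partial_\theta^j\varphi|\lesssim_\alpha\Theta\qquad(j\le2,\ \text{all }\alpha),\tag{3.2}$$
*where $\theta$ is the polar angle, and*
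$$I:=\int_{\mathbb R}f_Z(t)\,dt>0,\qquad f_Z:=-4\langle\kappa\bar\varphi D_+\varphi,Z\rangle.$$

*Proof.* Let $h>0$ be small. Until the last step, constants are independent of $h$.

**Step 1: construction.** Take $x_0,\nu$ from Lemma 3, and a nonzero $g_0\in C_c^\infty$ supported near $x_0$. Solve $(\partial_t+\nu\cdot D)g=0$ with $g(0)=g_0$. Then $|g(t,x)|=|g_0(x-t\nu)|$. Put
$$\varphi^{\rm app}=ihg\,e^{i(\nu\cdot x-t)/h}.$$
The transport equation gives $(\partial_t^2-D_-D_+)\varphi^{\rm app}=O(h\langle t\rangle^C)$ in $L^2$.

Let $\mathcal P=\partial_t-\mathcal D$. Solve $\mathcal P\Phi^0=0$ with initial value $(\varphi_t^{\rm app},D_+\varphi^{\rm app})(0)$. Apply to $\Phi^0$ a smooth time-frequency cutoff at scale $1/h$, equal to one near $|\omega|=1/h$ and supported in $\frac1{2h}\le|\omega|\le\frac2h$. Call the result $\Phi$.

On functions with this frequency support, $h\partial_t$ and its inverse are convolutions in $t$ with kernels $h^{-1}K(t/h)$, where $K$ is Schwartz. Let $\varphi$ be $\partial_t^{-1}$ of the first component of $\Phi$. Then $\Phi=(\varphi_t,D_+\varphi)$, the function $\varphi$ solves the required equation, and $\|\varphi(t)\|_{L^2}\lesssim h$. On bounded time intervals,
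$$(\varphi/h,\ D_+\varphi)=(i,-\nu)\,g\,e^{i(\nu\cdot x-t)/h}+O_{L^2}(h).\tag{3.3}$$
Conservation of $\|(h\mathcal D)^n\Phi^0\|_{L^2}$, ellipticity and finite speed of propagation give
$$\|\langle x\rangle^j(h\partial)^\alpha\Phi(t)\|_{L^2}\lesssim\langle t\rangle^j.\tag{3.4}$$

**Step 2: concentration near the light cone.** Put
$$S=t\partial_t+x\cdot D,\qquad \Omega=x_1D_2-x_2D_1,\qquad \tilde\Omega=\Omega+\operatorname{diag}(0,-i).$$
Since $[D_1,D_2]=-iB$, both $\mathcal PS-(S+1)\mathcal P$ and $[\mathcal P,\tilde\Omega]$ are multiplications by matrix symbols of order $-3$. For words $\Gamma^\alpha$ in $hS$ and $h\tilde\Omega$, induction gives
$$|\mathcal P\Gamma^\alpha\Phi|\lesssim h\langle x\rangle^{-3}\sum_{|\alpha'|<|\alpha|}|\Gamma^{\alpha'}\Phi|.\tag{3.5}$$

We have $\bar xD_+=x\cdot D+i\Omega$ and $xD_-=x\cdot D-i\Omega$. For any $F=(F_1,F_2)$, this gives an identity in the spirit of [KS]:
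$$\begin{pmatrix}t&\bar x\\x&t\end{pmatrix}F_t=\binom{(S+i\Omega)F_1+\bar x(\mathcal PF)_2}{(S-i\Omega)F_2+x(\mathcal PF)_1}.$$
The Hermitian matrix on the left has eigenvalues $t\pm r$. Hence
$$\big||t|-r\big|\,|F_t|\lesssim|SF|+|\tilde\Omega F|+|F|+r|\mathcal PF|.\tag{3.6}$$

Define
$$U_m=\sum_{j+|\alpha|\le m}\langle|t|-r\rangle^j|\Gamma^\alpha\Phi|,\qquad \|F\|_{(\lambda)}=\sup_t\frac{\|F(t)\|_{L^2}}{\lambda(t)},$$
where either $\lambda=1$, or $\lambda=\langle t\rangle^{1/2}\langle\sigma t\rangle^{15}$ with $0<\sigma\le1$.

Every $\Gamma^\alpha\Phi$ has the time-frequency support of Step 1. The convolutions representing $(h\partial_t)^{\pm1}$ are bounded for $\|\langle|t|-r\rangle^j\,\cdot\,\|_{(\lambda)}$, uniformly in $h$ and $\sigma$. By (3.5) and (3.6), we can therefore trade each power of $\langle|t|-r\rangle$ for one vector field:
$$\|U_m\|_{(\lambda)}\lesssim\sum_{|\alpha|\le m}\|\Gamma^\alpha\Phi\|_{(\lambda)}\qquad(m\le15).\tag{3.7}$$

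For $|\alpha|\le15$, the energy inequality, (3.4) and (3.5) give
$$\|\Gamma^\alpha\Phi(t)\|_{L^2}\lesssim1+h\Big|\int_0^t\langle t'\rangle^{-1}\|U_{15}(t')\|_{L^2}\,dt'\Big|.$$
For the second choice of $\lambda$, it follows that $\|U_{15}\|_{(\lambda)}\lesssim1+h\|U_{15}\|_{(\lambda)}$. This norm is finite by (3.4). Absorb the last term and let $\sigma\to0$ to get $\|U_{15}(t)\|_{L^2}\lesssim\langle t\rangle^{1/2}$.

For $|\alpha|\le14$, (3.5) now gives
$$\|\mathcal P\Gamma^\alpha\Phi\|_{L^2}\lesssim\langle t\rangle^{-2}\|U_{15}\|_{L^2}\lesssim\langle t\rangle^{-3/2},$$
which is integrable. Using (3.7) with $\lambda=1$, we conclude that
$$\sup_t\|U_{14}(t)\|_{L^2}\lesssim1.\tag{3.8}$$

**Step 3: conclusion.** By (3.8), $|f_Z(t)|\lesssim h\langle t\rangle^{-2}$. Dominated convergence and (3.3) give
$$\lim_{h\to0}\frac Ih=4\int|g_0(x)|^2\int_{\mathbb R}\operatorname{Im}(\bar Z\kappa\nu)(x+t\nu)\,dt\,dx>0.$$
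Fix a small $h$ for which $I>0$.

Estimate (3.8) bounds $\langle|t|-r\rangle^{11}\tilde\Omega^j\Phi$ in $L^2$ for $j\le3$. The same holds for its time primitive and time derivatives, by frequency localization. It then holds for all spatial derivatives, by local ellipticity of $\mathcal D$ and the commutator formula for $\tilde\Omega$.

The difference $\Omega-\partial_\theta$ is a symbol of order zero. Sobolev's inequality in $(r,\theta)$ on annuli of width one, and on a ball near the origin, gives
$$|\partial^\alpha\partial_\theta^j\varphi|\lesssim\langle r\rangle^{-1/2}\langle|t|-r\rangle^{-11}\lesssim\Theta\qquad(j\le2).\qquad∎$$

## 4. Sending in a packet from past infinity

In Sections 4 and 5 we fix $k\ge3$, $Q$, $Z$ and $\varphi$. Constants may depend on them. For small $\eta>0$ put
$$W=\eta^{-2/3},\qquad t_0=-2W,\qquad \Sigma=\{t\le t_0,\ t+r\ge-W\}.$$
On $\Sigma$ we have $r\ge|t|/2$.

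For large $r$, the variation of $w$ corresponding to $\varphi$ is $\tilde\varphi=(1+|Q|^2)(\bar R/R)\varphi$. It satisfies (3.2) and $\Box\tilde\varphi=\mathcal F'(Q)\tilde\varphi$. The coefficients on the right are symbols of order $-3$. Choose $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to one near zero, and set
$$p=\eta\,\chi\Big(\frac{t+r}W\Big)\tilde\varphi\qquad(t\le t_0).$$
For every $l$,
$$|p|_l\lesssim\eta\Theta,\qquad \|\mathcal N(p,p)\|_l\lesssim\eta^2|t|^{-3/2},\qquad \|\Box p\|_l\lesssim\eta|t|^{-3}+\eta W^{-8}|t|^{-2}.\tag{4.1}$$

To verify this, note that for $|t|/2\le r\le2|t|$,
$$(\partial_t+\partial_r)(\partial_t-\partial_r)(r^{1/2}\tilde\varphi)=r^{-3/2}(\partial_\theta^2+\tfrac14)\tilde\varphi+r^{1/2}\Box\tilde\varphi=O(|t|^{-2}\langle t+r\rangle^{-10}).$$
Integrate along $t-r=\text{const}$, starting from $r=|t|/2$ if $t+r\le0$ and from $r=2|t|$ otherwise. This gives
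$$(\partial_t-\partial_r)(r^{1/2}\tilde\varphi)=O(|t|^{-2}\langle t+r\rangle^{-8}).$$
All derivatives obey the same bound, since $\partial_t$, $\partial_r$ and $|t-r|^{-1}\partial_\theta$ commute with $\partial_t+\partial_r$. Now (4.1) follows from
$$\mathcal N(p,p)=(p_t-p_r)(p_t+p_r)-r^{-2}p_\theta^2,\qquad \Box p=\eta\chi\Box\tilde\varphi+\frac{2\eta\chi'}{Wr^{1/2}}(\partial_t-\partial_r)(r^{1/2}\tilde\varphi).$$

Define
$$\|e\|_{\sharp,l}=\sup_{t\le t_0}|t|^{4/5}\Big(\|\partial e\|_l+\frac{\|e\|_\infty}{\log|t|}\Big).$$

**Lemma 5.** *Let $\eta$ be small, and let $u\in\mathcal A$ satisfy $\delta:=\|u-Q\|_{X_k}\le\eta$. Let $b$ be the stereographic coordinate of $u(t+W,x)$ on $\Sigma$. There is a smooth wave map $u'$ on $\{t\le t_0\}$ that equals $u(t+W,x)$ for $t+r\le-W/2$ and has stereographic coordinate $b+p+e$ on $\Sigma$. If $e^0$ denotes the correction for $u=Q$, then*
$$\|e^0\|_{\sharp,k}\lesssim\eta^{9/5},\qquad \|e-e^0\|_{\sharp,k}\lesssim\delta.$$
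*For each $l\ge k$, the norm $\|e\|_{\sharp,l}$ is bounded in terms of $l$, $\eta$ and $\|u-Q\|_{X_l}$.*

*Proof.* Let $\Box^{-1}$ be the retarded Duhamel integral from $t=-\infty$. We seek a fixed point of
$$\mathcal M_b(e)=\Box^{-1}\big[\mathcal F(b+p+e)-\mathcal F(b)-\Box p\big]$$
among functions supported in $\{t+r\ge-W/2\}$. The map preserves this support condition.

In this proof we replace $\|f\|_k$ by the equivalent norm $\sum_{|\alpha|\le k}\vartheta^{|\alpha|}\|\partial^\alpha f\|_{L^2}$, with a small $\vartheta=\vartheta(k)$. For $\tau\ge2W$ write
$$[F]_\tau=\int_{-2\tau}^{-\tau}\|F\|_k\,dt,$$
with the spatial norm restricted to $\Sigma$. Cauchy–Schwarz in frequency gives
$$\big\||\nabla|^{-1}\sin(t|\nabla|)f\big\|_\infty\lesssim\log^{1/2}(2+|t|)\,\|f\|_{H^1}.$$
Together with the energy inequality, this yields
$$\|\Box^{-1}F\|_{\sharp,k}\le C_0\sup_{\tau\ge2W}\tau^{4/5}[F]_\tau.\tag{4.2}$$
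Here $C_0$ is absolute once $W$ is large in terms of $\vartheta$.

**Null form bounds.** Put $z=b-Q$. On $\Sigma$, with $|t|\simeq\tau$, the definition of $X_k$ gives
$$|z|_{k+1}\lesssim\delta\tau^{-3/4},\qquad \big\||\partial z|_k\big\|_{L^2}\lesssim\delta\tau^{-1/3},\qquad \int_{-2\tau}^{-\tau}\big\|\Theta|\partial z|_k\big\|_{L^2}dt\lesssim\delta\tau^{-3/10}.\tag{4.3}$$
The last bound follows by summing over unit slabs in $t+r$. The function $Q$ satisfies (4.3) with $\delta$ replaced by $1$.

Let $\|e\|_{\sharp,k}\le1$, $f=p+e$ and $w=Q+\sigma z+\sigma'f$, where $\sigma,\sigma'\in[0,1]$. Then
$$|e|_{k+1}\lesssim\tau^{-4/5}\log\tau,\qquad |w|_{k+1}+|f|_{k+1}\lesssim\tau^{-1/2}.$$
Use (4.1) for $\mathcal N(p,p)$, and $|\mathcal N(f_1,f_2)|_k\lesssim|\partial f_1|_k|\partial f_2|_k$ for all other pairs. We obtain
$$\begin{gathered}[\mathcal N(w,w)]_\tau\lesssim\tau^{-1/12},\qquad [\mathcal N(w,z)]_\tau\lesssim\delta\tau^{-1/12},\qquad [\mathcal N(w,f)]_\tau\lesssim\tau^{-3/10},\\
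[\mathcal N(z,f)]_\tau\lesssim\delta\tau^{-3/10},\qquad [p\,\mathcal N(w,z)]_\tau+[\bar p\,\mathcal N(w,z)]_\tau\lesssim\delta\tau^{-4/5}.\end{gathered}\tag{4.4}$$

**Contraction.** For $w=b+p+e$ and a variation $e'$,
$$\mathcal F'(w)e'=(G'(w)e')\,\mathcal N(w,w)+4\bar p\,\mathcal N(p,e')+\mathcal R,\qquad |\mathcal R|_k\lesssim\tau^{-5/4}|\partial e'|_k.$$
By Leibniz's rule, the middle term has norm at most $(C_1\eta^2+C_k\vartheta)|t|^{-1}\|\partial e'\|_k$, with $C_1$ independent of $k$. By (4.2) and (4.4), the Lipschitz constant of $\mathcal M_b$ on the unit ball is at most
$$C_0(C_1\eta^2+C_k\vartheta)+C_{k,\vartheta}W^{-1/12}\log W.\tag{4.5}$$
Choose $\vartheta$, and then $\eta$, so that this is at most $\frac12$.

**The source.** By (4.1), for $t\le t_0$,
$$\|\mathcal F(Q+p)-\mathcal F(Q)-\Box p\|_k\lesssim\eta|t|^{-3}+\eta^2|t|^{-5/2}+\eta^3|t|^{-2}\lesssim\eta^{5/3}|t|^{-2}.$$
Hence $\|\mathcal M_Q(0)\|_{\sharp,k}\lesssim\eta^{5/3}W^{-1/5}=\eta^{9/5}$.

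Next, $\Box(\mathcal M_b(e)-\mathcal M_Q(e))$ is the integral over $\sigma,\sigma'\in[0,1]$ of
$$G''(w)(z,f)\,\mathcal N(w,w)+2(G'(w)z)\,\mathcal N(w,f)+2(G'(w)f)\,\mathcal N(w,z)+2G(w)\,\mathcal N(z,f).$$
By (4.4), each term satisfies $[\,\cdot\,]_\tau\lesssim\delta\tau^{-4/5}$; in the third, split $f=p+e$. Thus $\|\mathcal M_b(e)-\mathcal M_Q(e)\|_{\sharp,k}\lesssim\delta$. The contraction principle gives $e$ and both estimates.

**Higher regularity.** Keep $\eta$ fixed and repeat the argument with $l$ in place of $k$, on $t\le-\tau_l$. Now $\delta$ is replaced by a constant depending on $\|u-Q\|_{X_l}$, and we use a correspondingly large ball. Since $C_0,C_1$ do not depend on $l$, the analogue of (4.5) is at most $\frac12$ if $\vartheta(l)$ is small and $\tau_l$ is large. The same Picard iterates therefore converge at regularity $l$ for $t\le-\tau_l$.

On $[-\tau_l,t_0]$, the function $e$ is bounded in $C^1$, and $b,p$ are bounded at regularity $l$. The usual tame energy estimate propagates the bound to $t_0$. ∎

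## 5. The impulse and the drift

Let $u^\eta$ be the solution given by Lemma 5 for $u=Q$, and let $\zeta$ be its coordinate. At time $t_0$, the difference $\zeta-\eta\varphi$ consists of three parts:

- the cutoff error, of size $O(\eta W^{-9})$;
- the contribution of $e^0$, of size $O(\eta^{9/5}W^{-4/5}\log W)=O(\eta^{7/3}\log W)$;
- a term $O(Qp^2)$ from the change of coordinates, of size $O(\eta^2W^{-3/2})$.

Therefore
$$\|\zeta-\eta\varphi\|_\infty+\|D(\zeta-\eta\varphi)\|_k\lesssim\eta^{9/4}\qquad\text{at }t=t_0.\tag{5.1}$$

Regard $y=(\zeta-\eta\varphi)(t_0)$ as independent of time. For $t\ge t_0$ write
$$\zeta=\eta\varphi+y+\xi,\qquad \Psi=\eta\Phi+\rho,\qquad \Phi=(\varphi_t,D_+\varphi).$$
Then $\xi(t_0)=0$, and $\|\xi\|_{k+1}+\|\rho\|_k\lesssim\eta^{9/4}$ at $t_0$. For a parameter $\tau\ge1$, put $\mu_\tau(x)=\langle x\rangle/(\langle x\rangle+\tau)$.

**Lemma 6.** *There is $C$ such that the following holds for all small $s>0$ and all $\eta\le\eta_0(s)$. The solution $u^\eta$ extends to $t_1=s\eta^{-2}$. On $[t_0,t_1]$,*
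$$\|\xi\|_{k+1}\le Cs,\qquad \|\xi_t\|_k+\|D_+\xi+2\bar\kappa\zeta^2\|_k\le C\eta^2,\qquad \|\partial(\mu_\tau\xi)\|_k\le C(\eta^2+\tau^{-1}).\tag{5.2}$$
*Moreover,*
$$|\langle\xi(t_1),Z\rangle-sI|\le Cs^2.\tag{5.3}$$

*Proof.* Put $m(t)=\eta^2(1+t-t_0)$. We make the bootstrap assumptions
$$\|\rho\|_k\le K\eta^2,\qquad \|\xi\|_{k+1}\le K^2m(t).\tag{5.4}$$
We choose $K$ large, then $s$ with $K^4\sqrt s\ll1$, and then $\eta$ small. In Steps 1–3, implicit constants are independent of all three.

Set $Y=\eta+K^2m$. Since $m\lesssim\eta^{4/3}+\eta^2\langle t\rangle$, we have $m\lesssim s$ and $m\langle t\rangle^{-1/2}\lesssim\sqrt s\,\eta$. Consequently
$$|\zeta|_{k+1}\lesssim\eta\Theta+\eta^2+|\xi|_{k+1}\lesssim Y,\qquad Y\langle t\rangle^{-1/2}\lesssim\eta,\qquad \int_{t_0}^{t_1}\frac{m}{\langle t\rangle}\,dt\lesssim s.\tag{5.5}$$

**Step 1: elliptic estimates.** By (2.3),
$$\xi_t=\rho_1+|\zeta|^2v,\qquad D_+\xi+2\bar\kappa\zeta^2=\rho_2+|\zeta|^2\beta-D_+y.\tag{5.6}$$
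We also have
$$\big\||\zeta|^2\Psi\big\|_k\lesssim\eta^3+\eta\langle t\rangle^{-1/2}K^4m^2+K\eta^2Y^2\lesssim s\eta^2.\tag{5.7}$$
Thus both left sides in (5.6) are $O(K\eta^2)$ in $\|\cdot\|_k$. Integrating the first in time gives $\|\xi\|_{L^2}\lesssim Km$.

Since $\|\bar\kappa\zeta^2\|_k\lesssim\eta^2+K^4m^2$, ellipticity of $D_+$ gives $\|\xi\|_{k+1}\lesssim Km$. This improves the second bound in (5.4).

The functions $\nabla\mu_\tau$, $\mu_\tau A$ and $\mu_\tau\kappa$, and all their derivatives, are $O(1/\tau)$. Using $\|\nabla f\|_{L^2}=\|\partial_+f\|_{L^2}$, we get
$$\|\partial(\mu_\tau\xi)\|_k+\big\|\mu_\tau|D\xi|_k\big\|_{L^2}\lesssim K\eta^2+K^2m/\tau.\tag{5.8}$$

**Step 2: the source.** By (2.4),
$$\rho_t=(\mathcal D+\mathfrak a)\rho+\eta\,\mathfrak a\Phi.\tag{5.9}$$
By (2.2),
$$|\mathfrak a\Phi|_k\lesssim\Theta\,|\zeta|_k\big(\langle x\rangle^{-2}+\eta\Theta+|Dy|_k+|D\xi|_k\big).$$
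At each fixed time, apply (5.8) with $\tau=\langle t\rangle$, noting that $\Theta\lesssim\langle t\rangle^{-1/2}\mu_{\langle t\rangle}$. This gives
$$\|\mathfrak a\Phi\|_k\lesssim\frac Y{\langle t\rangle^2}+\frac{\eta Y}{\langle t\rangle}+\frac{\eta^3}{\langle t\rangle^{1/2}}+\frac Y{\langle t\rangle^{1/2}}\Big(K\eta^2+\frac{K^2m}{\langle t\rangle}\Big).$$
By (5.5),
$$\sup_t\|\mathfrak a\Phi\|_k+\int\|\mathfrak a\Phi\|_k\,dt\lesssim\eta\tag{5.10}$$
on the bootstrap interval.

**Step 3: the energy estimate.** Let $\mathcal E=\sum_{j\le k}\|\partial_t^j\rho\|_{L^2}$. Ellipticity of $\mathcal D$ and (5.9) give
$$\|\rho\|_k\lesssim\mathcal E+Y\|\rho\|_{k-1}+\eta^2.$$
Since $Y$ is small, $\|\rho\|_k\lesssim\mathcal E+\eta^2$.

Differentiate (5.9) at most $k$ times in $t$. The operator $\mathcal D+\mathfrak a$ is skew-adjoint and $\mathcal D$ is static. The commutators therefore involve only $\mathfrak a_t$, for which
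$$|\mathfrak a_t|_{k-1}\lesssim|\zeta_t|_k\lesssim\eta\langle t\rangle^{-1/2}+K\eta^2.$$
Hence
$$\mathcal E'\lesssim\big(\eta\langle t\rangle^{-1/2}+K\eta^2\big)(\mathcal E+\eta^2)+\eta\|\mathfrak a\Phi\|_k.$$
The coefficient in the first bracket has integral $O(1)$ on $[t_0,t_1]$. Gronwall's inequality and (5.10) give $\|\rho\|_k\lesssim\eta^2$.

For large $K$ this closes the bootstrap, so the solution extends to $t_1$ and (5.2) holds. From now on $K$ is fixed.

**Step 4: the displacement.** We adapt $Z$ to the drifting soliton. Let $a^\flat$ be the spatial part of $a[\xi]$. Since $q\in L^2\cap L^\infty$, formula (2.2) and the bounds above give
$$\|a^\flat\|_{L^1\cap L^\infty}\lesssim m,\qquad \|\partial_ta^\flat\|_{L^1\cap L^\infty}\lesssim\eta^2.$$
Set $\gamma=\frac1{2\pi x}*(ia^\flat_+)$. Then
$$\partial_+\gamma=ia^\flat_+,\qquad \|\gamma\|_\infty\lesssim m,\qquad \|\gamma_t\|_\infty\lesssim\eta^2,\qquad \gamma(t_0)=0.$$
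In particular $(D_+-ia_+^\flat)(e^\gamma Z)=0$. Integrating by parts in the first equation of (2.4),
$$\frac d{dt}\langle v,e^\gamma Z\rangle=\big\langle ia_0v-i(a-a^\flat)_-\beta,\ e^\gamma Z\big\rangle+\langle v,\gamma_te^\gamma Z\rangle.$$

Pointwise, (2.2) gives
$$a_0=O(Y\eta\Theta+\eta^2),\qquad (a-a^\flat)_-=-4i\eta\kappa\bar\varphi+O(Y\eta\Theta+\eta^2).$$
Insert $\Psi=\eta\Phi+\rho$ and $e^\gamma=1+O(Y)$. By (3.1) and (5.5),
$$\frac d{dt}\langle v,e^\gamma Z\rangle=\eta^2f_Z(t)+O\big(\eta^3\langle t\rangle^{-3/2}+\eta^4\big).$$

The pairing $\langle\varphi_t,Z\rangle$ is constant because $D_+Z=0$. It tends to zero by (3.1), so it vanishes. Thus $\langle v,Z\rangle(t_0)=O(\eta^{9/4})$, and
$$\langle v,e^\gamma Z\rangle=\eta^2\int_{t_0}^tf_Z+O(s\eta^2).$$
On the other hand, (5.6), (5.7) and (3.1) give
$$\langle\xi_t,Z\rangle=\langle v,e^\gamma Z\rangle+O\big(s\eta^2+\eta\langle t\rangle^{-3/2}\big).$$
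Integrate over $[t_0,t_1]$. Since $f_Z\in L^1$, $t_0\to-\infty$ and $\eta^2t_0\to0$, we obtain $\langle\xi(t_1),Z\rangle=sI+O(s^2)+o(1)$ as $\eta\to0$. This proves (5.3). ∎

## 6. Controllability

For $Q,Q'\in M$ and $k\ge3$, write $Q\rightsquigarrow_kQ'$ if the following holds. For every $\varepsilon>0$ there are $\delta>0$, $T\ge1$ and a map
$$\mathcal T:\{u\in\mathcal A:\|u-Q\|_{X_k}<\delta\}\to\{u\in\mathcal A:\|u-Q'\|_{X_k}<\varepsilon\}$$
with two properties:

1. $\mathcal Tu(t,x)=u(t+T,x)$ for $t+r\le-T$.
2. For every $l\ge k$, if $u$ ranges over a subset on which $\|u-Q\|_{X_l}$ is bounded, then $\|\mathcal Tu-Q'\|_{X_l}$ is bounded. The derivatives of $\mathcal Tu$ of order at most $l-1$ are then also bounded on each compact subset of $\{t\le0,\ t+r\ge-T\}$.

Composing the maps and adding the times shows that this relation is transitive. By the triangle inequality, $\{Q':Q\rightsquigarrow_kQ'\}$ is closed in $M$.

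**Proposition 7.** *Fix $k\ge3$, $Q\in M$ and a tangent vector $Z\ne0$ at $Q$. There are $c,C>0$ such that, for every small $s>0$, some $Q_s\in M$ satisfies $Q\rightsquigarrow_kQ_s$ and has a coordinate $\zeta_s$ with*
$$\|\zeta_s\|_{H^2}\le Cs,\qquad \langle\zeta_s,Z\rangle\ge cs.$$

*Proof.* **Step 1: the endpoint.** Along a sequence $\eta\to0$, the functions $\xi(t_1)$ of Lemma 6 converge weakly in $H^{k+1}$ to some $\zeta_s$. The stated bounds follow from (5.2) and (5.3).

By (5.2), $D_+\zeta_s+2\bar\kappa\zeta_s^2=0$. The corresponding map $Q_s$ is therefore holomorphic. It tends to $0$ at infinity, so it is rational. It has degree $d$ because it is uniformly close to $Q$. Since $Q_s-Q$ is square integrable near infinity, $Q_s=1/x+O(|x|^{-2})$. Thus $Q_s\in M$.

**Step 2: convergence in the exterior norm.** We claim that, along this sequence,
$$\|u^\eta(t_1+\cdot)-Q_s\|_{X_k}\to0.\tag{6.1}$$
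Put $\tau=t_1-t$. The relevant region is $r\ge\tau$.

For $t\le t_0$, the packet $p$ vanishes near this region, and $\tau\lesssim t_1|t|/W$. By (2.1) and Lemma 5, the contribution of $e^0$ is
$$O\big(\eta^{9/5}(t_1/W)^{4/5}\big)=O(\eta^{11/15}).$$
The contribution of $Q-Q_s$ tends to zero because $\tau\ge t_1$.

For $t_0\le t\le t_1$ we have $\tau\le2t_1$. By (2.5), it suffices to treat the three terms of
$$\zeta-\zeta_s=y+\eta\varphi+(\xi-\zeta_s).$$

*The term $y$.* By (2.1) and (5.1), it contributes $O(\eta^2t_1^{4/5})=o(1)$.

*The term $\eta\varphi$.* In the region considered, $\Theta\lesssim t_1^{-1/2}$. On a slab $c\le t+r\le c+1$ with $c\ge t_1$, the $L^2$ norm of $\Theta$ is $O(\langle|t|+t-c\rangle^{-9})$, whose integral over $[t_0,t_1]$ is $O(1)$. The three parts of the exterior norm are therefore $O(\eta t_1^{1/4})$, $O(\eta t_1^{1/3})$ and $O(\eta)$. All tend to zero.

*The term $\xi-\zeta_s$.* We use the interpolation inequality
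$$\|f\|_\infty\lesssim\|f\|_{L^2}^{1/10}\|\nabla f\|_{H^1}^{9/10}.\tag{6.2}$$
Apply it to $\mu_\tau\xi$ and use (5.2), with $\eta^2\lesssim1/\tau$. For $\tau\ge1$ this gives
$$\sup_{r\ge\tau}|\xi|_{k+1}\lesssim\tau^{-9/10},\qquad \big\||D\xi|_k\big\|_{L^2(r\ge\tau)}\lesssim\tau^{-1}.$$
The symbol $\zeta_s$ obeys the same bounds. By (2.1), the contribution of large $\tau$ is uniformly small.

Along any sequence of times with $\tau$ bounded, (5.2) shows that $\xi(t)\to\zeta_s$ weakly in $H^{k+1}$, and hence strongly in $H^k_{\rm loc}$. Since $A$ and $\kappa$ decay at infinity,
$$\partial_+(\xi-\zeta_s)=i(A_1+iA_2)(\xi-\zeta_s)-2\bar\kappa(\zeta^2-\zeta_s^2)+O(\eta^2)\to0\quad\text{in }H^k.$$
Together with $\|\xi_t\|_k\lesssim\eta^2$ and (6.2), this gives $\|\xi-\zeta_s\|_\infty+\|D(\xi-\zeta_s)\|_k\to0$. This proves (6.1).

**Step 3: the map $\mathcal T$.** Given $\varepsilon$, fix $\eta$ so that the norm in (6.1) is less than $\varepsilon/2$. For $u\in\mathcal A$ with $\|u-Q\|_{X_k}<\delta$, let $u'$ be given by Lemma 5.

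Let $\delta\to0$ with $\eta$ fixed. By the local theory, $u\to Q$ on $[-W,0]$. Lemma 5 then shows that the data of $u'$ at $t_0$ tend to those of $u^\eta$. Hence $u'$ extends to $t_1$, and
$$\sup_{[t_0,t_1]}\big(\|u'-u^\eta\|_\infty+\|\partial(u'-u^\eta)\|_k\big)\to0.$$
For $t\le t_0$, the difference $(b-Q)+(e-e^0)$ contributes $O_\eta(\delta)$ to the exterior norm based at $t_1$. So, for small $\delta$, the map $\mathcal Tu=u'(t_1+\cdot)$ satisfies $\|\mathcal Tu-Q_s\|_{X_k}<\varepsilon$.

By Lemma 5 and finite speed of propagation, $u'(t,x)=u(t+W,x)$ for $t+r\le-W$. This is property 1 with $T=t_1+W$.

For property 2, the bounds for $t\le t_0$ follow from the $X_l$ bound on $u$ and the last assertion of Lemma 5. The bounds on $[t_0,t_1]$ follow from persistence of regularity, applied first to $u$ on $[-W,0]$ and then to $u'$. These bounds also show that $\mathcal Tu\in\mathcal A$. ∎

**Proposition 8.** *For all $Q_a,Q_b\in M$ and $k\ge3$, we have $Q_a\rightsquigarrow_kQ_b$.*

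*Proof.* We use a nearest-point argument, as in Bony [B]. The set $\mathcal S=\{Q':Q_a\rightsquigarrow_kQ'\}$ is closed in $M$, and it is nonempty by Proposition 7. Suppose $\mathcal S\ne M$.

Since $M\subset\mathbb C^{2d-1}$ is open and connected, $\mathcal S$ has a boundary point in $M$. Choose $Q^*\in M\setminus\mathcal S$ so close to it that $Q^*$ has a nearest point $Q\in\mathcal S$ for the Euclidean distance between coefficients.

Near $Q$, the map from coefficients to the coordinate $\zeta\in L^2$ is smooth and has injective differential. Hence there is a tangent vector $Z\ne0$ such that $\langle\cdot,Z\rangle$, restricted to tangent vectors, is the real scalar product with $Q^*-Q$.

Take $Q_s$ from Proposition 7. By transitivity, $Q_s\in\mathcal S$. As $s\to0$, the maps $Q_s$ converge uniformly to $Q$, so their zeros, poles and coefficients converge. In the coefficient space we therefore have
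$$|Q_s-Q|\lesssim s,\qquad (Q^*-Q)\cdot(Q_s-Q)=\langle\zeta_s,Z\rangle+O(s^2)\ge cs/2.$$
For small $s$, the point $Q_s$ is closer to $Q^*$ than $Q$ is. This is a contradiction. ∎

## 7. Proof of Theorem 1

Choose $Q_1,Q_2,\ldots\in M$ so that every tail of the sequence is dense, and put $k_n=k+n$. Start with a small $\varepsilon_0$.

Given $\varepsilon_n$, apply $Q_{n+1}\rightsquigarrow_{k_n}Q_n$ with tolerance $\varepsilon_n$ to obtain $\delta_n$, $T_n$ and $\mathcal T_n$. Then choose $\varepsilon_{n+1}\le\delta_n$. By the local theory, we can take each $\varepsilon_n$, $n\ge1$, so small that every $u\in\mathcal A$ with $\|u-Q_n\|_{X_{k_n}}<\varepsilon_n$ satisfies
$$\operatorname{excess}(u)\le\frac1n,\qquad \|u-Q_n\|_{C^n([-3n,0]\times\mathbb R^2)}\le\frac1n.\tag{7.1}$$

For $N\ge n$ define
$$u_n^N=\mathcal T_n\mathcal T_{n+1}\cdots\mathcal T_{N-1}Q_N,\qquad L_n=T_0+\dots+T_{n-1}\ge n,$$
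with $u_N^N=Q_N$. These compositions are defined, and $\|u_n^N-Q_n\|_{X_{k_n}}<\varepsilon_n$. By property 1,
$$u_0^N(t,x)=u_n^N(t+L_n,x)\qquad\text{for }t+r\le-L_n.\tag{7.2}$$

Fix $n$ and apply property 2, with $l=k_n$, to $\mathcal T_{n-1},\dots,\mathcal T_0$ in turn. It shows that $u_0^N-Q_0$, for $N\ge n$, is bounded in $X_{k_n}$. It also shows that $u_0^N$ is bounded in $C^{k_n-1}$ on compact subsets of $\{t\le0,\ t+r\ge-L_n\}$.

Since $k_n,L_n\to\infty$, a subsequence of $u_0^N$ converges in $C^\infty_{\rm loc}$ to a smooth wave map $u$ on $\{t\le0\}$. Its data satisfy $\partial u(0)\in H^l$ for all $l$. They satisfy (a) if $\varepsilon_0$ was chosen small enough.

The cylinder $\{|t+L_n+2n|\le n,\ r\le n\}$ lies in $\{t+r\le-L_n\}$. By (7.1) and (7.2), $u$ is within $1/n$ of $Q_n$ in $C^n$ on this cylinder. Since every tail of $(Q_n)$ is dense, every $Q\in M$ is a limit of time translates of $u$ in $C^\infty_{\rm loc}$.

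Finally, (7.1) and (7.2) bound the excess of $u(t)$ in $\{r\le|t|-L_n\}$ by $1/n$, for all $t\le-L_n$. Reversing time gives (b) and (c). ∎

## References

[BKT] I. Bejenaru, J. Krieger, D. Tataru, *A codimension-two stable manifold of near soliton equivariant wave maps*, Anal. PDE 6 (2013).

[B] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

[CHS1] X. Chen, J. Holmer, S. Shen, *A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation*, arXiv:2611.17291.

[CHS2] X. Chen, J. Holmer, S. Shen, *Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation*, arXiv:2611.17243.

[CHS3] X. Chen, J. Holmer, S. Shen, *Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences*, arXiv:2612.11685.

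[DJKM1] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Soliton resolution along a sequence of times for the focusing energy critical wave equation*, Geom. Funct. Anal. 27 (2017).

[DJKM2] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Universality of blow up profile for small blow up solutions to the energy critical wave map equation*, arXiv:1612.04927.

[DKMM] T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, *Soliton resolution for critical co-rotational wave maps and radial cubic wave equation*, Comm. Math. Phys. 391 (2022).

[EM] M. Engelstein, D. Mendelson, *Non-uniqueness of bubbling for wave maps*, Ars Inven. Anal. (2022), Paper No. 5.

[G] R. Grinis, *Quantization of time-like energy for wave maps into spheres*, arXiv:1601.07452.

[JL] J. Jendrej, A. Lawrie, *Soliton resolution for energy-critical wave maps in the equivariant case*, arXiv:2106.10738.

[JLS] J. Jendrej, A. Lawrie, W. Schlag, *Continuous in time bubble decomposition for the harmonic map heat flow*, arXiv:2304.05927.

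[KS] S. Klainerman, T. Sideris, *On almost global existence for nonrelativistic wave equations in 3D*, Comm. Pure Appl. Math. 49 (1996).

[M] F. Merle, *Construction of solutions with exactly k blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).

[P] M. Pillai, *Global, non-scattering solutions to the energy critical wave maps equation*, arXiv:2010.08086.

[SS] J. Shatah, M. Struwe, *Geometric Wave Equations*, Courant Lecture Notes 2, 1998.
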